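\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Gp}{\mathbb{G}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Mat}{\mathcal{M}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\Be}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\E}{\mathbb{E}}

\title[Hydrodynamics of the Lowest Landau Level]{Para-differential Calculus on the Fuzzy Sphere and Hydrodynamics of the Lowest Landau Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

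\begin{document}
\begin{abstract}
We derive the two-dimensional Euler equation from the many-body dynamics of fermions in the lowest Landau level of the sphere with logarithmic interaction. The limit holds for all times and for bounded densities, including vortex patches. For the Coulomb interaction we derive the surface quasi-geostrophic equation, as long as its solution is smooth. We also prove that Zeitlin's matrix model obeys Yudovich's stability estimate uniformly in the size of the matrices, and that it converges at an algebraic rate for bounded vorticity. The proofs rest on a Littlewood-Paley theory for matrices, in which representation theory supplies the spectral localization of products.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns two finite dimensional systems that are expected to behave like an ideal fluid on the sphere: the Hamiltonian of the fractional quantum Hall effect, and Zeitlin's matrix model. Both are built on the algebra of $N\times N$ matrices with its action of $\mathrm{SU}(2)$, known as the \emph{fuzzy sphere}. We carry over to this algebra the representation-theoretic approach to para-differential calculus of Shao \cite{Shao}, and use it to justify the fluid description as $N\to\infty$.

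\subsection{Quantum Hall Fluids and Matrix Hydrodynamics}
The fluid equations in question have the form
\begin{equation}\label{Fluid}
\partial_t\omega=\{\psi,\omega\},\qquad \psi(x)=\int_{\Sp}v(x,y)\,\omega(y)\,dy .
\end{equation}
For $v=-2\log|x-y|$ this is the Euler equation. By Yudovich's theorem \cite{Yud} it is globally well-posed for bounded $\omega$. For $v=|x-y|^{-1}$ it is the surface quasi-geostrophic (SQG) equation.

In Haldane's model of the quantum Hall effect \cite{Haldane}, $M$ electrons move on a sphere that encloses a magnetic monopole. They are confined to the lowest Landau level, a space of dimension $N$, and the Hamiltonian is the pair interaction $v$ compressed to that space. The Fourier modes of the projected density satisfy a deformation of the Poisson algebra \cite{GMP}. This is one reason why physicists describe the electrons as a vortex fluid; see Wiegmann \cite{Wieg}. The problem is to derive (\ref{Fluid}) from the $M$-body Schr\"odinger equation, for the singular interactions above and at a fixed filling fraction $M/N$.

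Several neighboring limits have been established. For classical particles, the modulated energy method of Duerinckx \cite{Due} and Serfaty \cite{Ser} gives smooth solutions of equations of this type, and Rosenzweig \cite{Ros} reached bounded vorticity for point vortices. Golse and Paul \cite{GP} adapted the method to quantum particles. Ben Porat \cite{BP} used it to obtain smooth Euler flows from a planar magnetic Schr\"odinger equation in a semiclassical regime, without projection to a Landau level. Closest to our scaling, P\'erice and Rougerie \cite{PR} derived a drift equation for fermions in a strong magnetic field, starting from the Hartree equation with regular potentials. We know of no derivation from the projected many-body Hamiltonian with a singular interaction.

Zeitlin's model \cite{Zei1,Zei2} is the classical counterpart of this Hamiltonian. It replaces the vorticity by a Hermitian matrix and the Poisson bracket by the commutator, using Hoppe's matrix harmonics \cite{HY}. The flow is isospectral, so it has discrete versions of all the Casimir invariants. Convergence was proved by Gallagher \cite{Gal} on the torus and by Modin and Viviani \cite{MV} on the sphere. Stability questions are studied in \cite{MP,MM,Vra}, and white noise vorticity in \cite{FPV}. As far as we know, the available error estimates require several derivatives of the vorticity. For bounded vorticity one can argue by compactness and uniqueness, but this yields neither a rate nor a stability estimate for the matrix flow.

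\subsection{Littlewood-Paley Theory from Representation Theory}
Bony's calculus \cite{Bony} depends on knowing where the spectrum of a product lies. The key observation of \cite{Shao} is that, on a compact Lie group, the decomposition of tensor products gives this information exactly, both from above and from below. Together with the kernel estimates of Fischer \cite{Fis}, it allows dyadic analysis to be done globally, without coordinates.

That argument uses only the equivariance of the product. It therefore applies to the product of matrices, with constants independent of their size. Noncommutative function spaces and para-products have been developed before when the symmetry group is abelian; see \cite{XXY,McD,Laf}. On the fuzzy sphere, the usual tool is the asymptotic calculus of Toeplitz operators \cite{BMS,CP}, which treats two matrices with regular symbols. This does not suffice for stability, because one of the two matrices is then an error about which only the energy is known.

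\subsection{Organization of the Paper}
Section \ref{S2} fixes the harmonic analysis of the fuzzy sphere. Section \ref{S3} proves the main analytic result, Theorem \ref{Bracket}: the rescaled commutator with a matrix of frequency at most $\Lambda$ acts on \emph{all} matrices like a vector field of size $\Lambda$. Spectral localization then gives a commutator estimate for Fourier multipliers, Theorem \ref{Comm}. It is a matrix counterpart of the inequality behind the method of \cite{Ser}.

The applications are in Section \ref{S4}. Let $\D(t)$ be the mean square distance, in the energy norm, between the projected density of the $M$ fermions and a solution of (\ref{Fluid}); see (\ref{DefD}). Theorem \ref{Hall} states that
$$
\D(t)\le C\big(\D(0)+M^{-1/2}\big)^{\exp(-Ct)}
$$
for the logarithmic interaction and any bounded solution. For the Coulomb interaction and a smooth solution, it states that $\D(t)^2\le Ce^{Ct}(\D(0)^2+\sqrt N/M)$. All Riesz interactions are covered, and the initial state may be arbitrarily correlated. Proposition \ref{Slater} shows that every bounded density allowed by the Pauli principle arises from suitable initial states. For Zeitlin's model, Theorem \ref{Stab} is Yudovich's stability estimate with constants independent of $N$. Theorem \ref{Conv} gives the convergence rate $N^{-\frac12\exp(-Ct)}$ for bounded vorticity.

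There are three difficulties. First, the error has frequencies up to $N$, while the symbolic calculus is effective only up to $\sqrt N$. Second, a bounded vorticity already costs one logarithm, and Gr\"onwall's argument cannot afford another. Third, the projected interaction decays like a Gaussian beyond frequency $\sqrt N$, so the energy does not control those modes. We control them by the Pauli principle.

The relative energy argument itself follows \cite{Bre,Due,Ser}. Adapting the smoothing scale to the size of the error is a classical device; compare Chemin's estimate for the inviscid limit \cite{Che}.

\section{Preliminary: Harmonic Analysis on the Fuzzy Sphere}\label{S2}
Throughout, $\Gp=\mathrm{SU}(2)$, and both $\Gp$ and $\Sp\subset\mathbb R^3$ carry their invariant probability measures. The distance $|x-y|$ is Euclidean, and $\{f,h\}=x\cdot(\nabla f\times\nabla h)$. Inner products are linear in the second argument. Implicit constants never depend on $N$ or $M$.

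\subsection{Matrix Harmonics and Spectral Localization}
Let $N\ge2$, and let $\pi$ be the irreducible representation of $\Gp$ on $V=\mathbb C^N$. It has spin $s=(N-1)/2$ and Hermitian generators $J_1,J_2,J_3$, with $[J_1,J_2]=iJ_3$ and cyclically. On $\Mat=\mathrm{End}(V)$ we use the operator norm $\|\cdot\|_\infty$, the inner product $\langle A,B\rangle=N^{-1}\Tr(A^*B)$ and its norm $\|\cdot\|_2$. Set
$$
\{A,B\}_N=\frac1{i\hbar}[A,B],\quad \hbar=\frac1s,\qquad \nabla_aA=-i[J_a,A],\qquad \Delta=\sum_{a=1}^3\nabla_a^2 .
$$
On Hermitian matrices, the form $\langle\{A,B\}_N,C\rangle$ is real and totally antisymmetric.

The group acts on matrices by $\tau_gA=\pi(g)A\pi(g)^*$ and on functions by $\tau_gf(x)=f(g^{-1}x)$. We have $\Mat=\bigoplus_{\ell=0}^{N-1}\Mat_\ell$, where $\Mat_\ell$ is irreducible of spin $\ell$ and $-\Delta=\ell(\ell+1)$ on it. Write $A_\ell$ for the component of spin $\ell$ of a matrix or a function. We say that $A$ has \emph{frequency at most $\Lambda$} if $A_\ell=0$ for $\ell>\Lambda$. For matrices and functions alike,
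$$
\|\nabla A\|_2^2=\sum_\ell\ell(\ell+1)\|A_\ell\|_2^2,\qquad
\|A\|_{-1}^2=\sum_{\ell\ge1}\frac{\|A_\ell\|_2^2}{\ell(\ell+1)} .
$$

The next lemma is the matrix version of the spectral localization property in \cite{Shao}.
\begin{lemma}\label{Loc}
If $A\in\Mat_\ell$ and $B\in\Mat_{\ell'}$, then $AB$ has components only in the spins $k$ with $|\ell-\ell'|\le k\le\ell+\ell'$. The same holds for products of functions on $\Sp$ or on $\Gp$.
\end{lemma}
\begin{proof}
Multiplication is an equivariant linear map on $\Mat_\ell\otimes\Mat_{\ell'}$. By the Clebsch-Gordan rule this tensor product contains only the stated spins. The proof for functions is identical.
\end{proof}

If $F$ has frequency at most $\Lambda$, then $\theta\mapsto e^{-i\theta J_a}Fe^{i\theta J_a}$ is a trigonometric polynomial of degree at most $\Lambda$. Bernstein's inequality gives
\begin{equation}\label{Bern}
\|\nabla_aF\|_\infty\le\Lambda\|F\|_\infty .
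\end{equation}
In the same way, a function on $\Sp$ of frequency at most $\Lambda$ satisfies $|f(x)-f(y)|\le\frac\pi2\Lambda\|f\|_\infty|x-y|$.

\subsection{Coherent States and Symbolic Calculus}
For $x\in\Sp$ let $e_x$ be a unit vector with $(x\cdot J)e_x=se_x$, and let $P_x$ be the orthogonal projection onto it. The Toeplitz operator of a function and the symbol of a matrix are
$$
Tf=N\int f(x)P_x\,dx,\qquad \sigma A(x)=\langle e_x,Ae_x\rangle .
$$
The following facts are classical \cite{Ber}. The maps $T$ and $\sigma$ are equivariant, adjoint to each other, and contractive for $\|\cdot\|_\infty$. One has $T1=I$, $\sigma J_a=sx_a$ and $Tx_a=J_a/(s+1)$. The Berezin transform $\Be=\sigma T$ is the Markov operator with kernel $N\big(\frac{1+x\cdot y}2\big)^{N-1}$. Its eigenvalue on spin $\ell$ is
$$
\beta_\ell=\prod_{k=1}^\ell\frac{N-k}{N+k}.
$$
This formula implies
\begin{equation}\label{Beta}
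\begin{gathered}
1-\frac{\ell(\ell+1)}N\le\beta_\ell\le e^{-\ell(\ell+1)/N},\qquad
0\le\beta_\ell-\beta_{\ell+1}\le\frac{2(\ell+1)}N\beta_\ell,\\
\beta_\ell\gtrsim1\quad\text{for }\ell\le\min(2\sqrt N,N-1).
\end{gathered}
\end{equation}
The map $\U A=\sum_\ell\beta_\ell^{-1/2}\sigma A_\ell$ is an isometry from $\Mat$ onto the functions of frequency at most $N-1$. It is the usual identification of matrix harmonics with spherical harmonics.

\begin{lemma}\label{Upper}
If $F$ has frequency at most $\Lambda\le\sqrt N/8$, then $F=Tf$ for a function $f$ of frequency at most $\Lambda$, and $\|F\|_\infty\le\|f\|_\infty\le2\|\sigma F\|_\infty\le2\|F\|_\infty$.
\end{lemma}
\begin{proof}
Take $f=\sum_{\ell\le\Lambda}\beta_\ell^{-1}\sigma F_\ell$. The mean of $|x-y|^2$ against the kernel of $\Be$ is $2(1-\beta_1)=4/(N+1)$. Bernstein's inequality therefore gives $\|\sigma F-f\|_\infty=\|\Be f-f\|_\infty\le\frac\pi8\|f\|_\infty$.
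\end{proof}

We lift functions from $\Sp$ to $\Gp$ by means of the north pole. Let $Z_\pm$ be the complex left-invariant vector fields corresponding to $J_\pm=J_1\pm iJ_2$. They preserve the spin. On functions of spin $\ell$ their $L^2$ operator norm is at most $\sqrt{\ell(\ell+1)}$. Combining this with Bernstein's inequality, we get
\begin{equation}\label{BernZ}
\|Z_\pm u\|_p\le2\Lambda\|u\|_p,\qquad p=2,\infty,
\end{equation}
for functions $u$ on $\Gp$ of frequency at most $\Lambda$, where $\Lambda\ge1$. If $f$ is a function on $\Sp$ of spin $\ell$, then $Z_\pm^kf=0$ for $k>\ell$. For $k\le\ell$,
\begin{equation}\label{Sym}
Z_+^kZ_-^kf=\frac{(\ell+k)!}{(\ell-k)!}f=Z_-^kZ_+^kf .
\end{equation}

The following exact formula is known; see \cite{Pre}. We include the proof to fix the normalization.
\begin{proposition}\label{Star}
Let $a=\sigma A$ and $b=\sigma B$. Then
$$
\sigma\{A,B\}_N=\sum_{k=1}^{N-1}\gamma_k\Gamma_k(a,b),\qquad
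\Gamma_k(a,b)=Z_-^ka\,Z_+^kb-Z_+^ka\,Z_-^kb,
$$
and the first term equals $\{a,b\}$. If $N\ge64$ and one of $A,B$ has frequency at most $\sqrt N$, then only the terms with $k\le\sqrt N$ contribute, and for those $|\gamma_k|\le N(2/N)^k/k!$.
\end{proposition}
\begin{proof}
Let $e$ be the highest weight vector and $A^g=\pi(g)^*A\pi(g)$, so that $a(g)=\langle e,A^ge\rangle$ and $Z_\pm A^g=[A^g,J_\pm]$. Since $J_+e=0$,
$$
Z_-^ka=\langle e,A^gJ_-^ke\rangle,\qquad Z_+^kb=(-1)^k\langle J_-^ke,B^ge\rangle .
$$
The vectors $J_-^ke$, $0\le k\le N-1$, form an orthogonal basis with squared norms $k!(N-1)!/(N-1-k)!$. Inserting this basis between $A^g$ and $B^g$ gives the formula with
$$
\gamma_k=\frac{(-1)^k(N-1)}{2i}\cdot\frac{(N-1-k)!}{k!\,(N-1)!}.
$$
The bound on $\gamma_k$ follows. The term $\gamma_1\Gamma_1$ is an invariant antisymmetric bilinear form in the gradients, hence a multiple of the Poisson bracket. Taking $A=J_1$ and $B=J_2$ shows that the multiple is $1$.
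\end{proof}

\section{Para-differential Estimates for the Matrix Bracket}\label{S3}
\subsection{Littlewood-Paley Decomposition}
Let $\phi$ be a smooth even function, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. For $K\ge1$ and integers $j\ge1$ put
$$
S_K=\phi\big(\sqrt{-\Delta}/K\big),\qquad \vartheta_j=S_{2^j}-S_{2^{j-1}} .
$$
Then $S_KA$ has frequency at most $K$, and $A=A_0+\sum_{j\ge1}\vartheta_jA$. Moreover $\vartheta_jS_K=0$ for $2^j\ge4K$.

We use the standard kernel estimate on compact Lie groups \cite{Fis}, which is also the starting point of \cite[Section 3]{Shao}. If $h\in C_0^\infty(\mathbb R)$ is even, then
\begin{equation}\label{Ker}
h\big(\sqrt{-\Delta}/K\big)=\int_\Gp\kappa(g)\,\tau_g\,dg,\qquad
\int\kappa=h(0),\qquad\int|\kappa(g)|\,|g|^p\,dg\lesssim_{h,p}K^{-p}
\end{equation}
for all $p\ge0$. Here $|g|$ is the distance to the identity, and $\kappa$ depends only on $h$ and $K$. Each $\tau_g$ is an isometry for $\|\cdot\|_\infty$. Thus $S_K$ is uniformly bounded for this norm, on matrices as well as on functions, and
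\begin{equation}\label{LP}
\|\vartheta_j(-\Delta)^{-1}A\|_\infty\lesssim4^{-j}\|A\|_\infty,\qquad
\|\vartheta_jf\|_\infty\lesssim8^{-j}\|f\|_{C^3}.
\end{equation}
For the second bound, write $\vartheta_jf=\vartheta_j(-\Delta)^{-1}(-\Delta f)$ and use that the kernel has mean zero.

\subsection{The Bracket Estimate}
The trivial bound for $\{F,\cdot\}_N$ is $N\|F\|_\infty$. The following theorem replaces it by the bound one expects from the Poisson bracket, with no restriction on the frequencies.

\begin{theorem}\label{Bracket}
Let $\Lambda\ge1$, and let $F\in\Mat$ have frequency at most $\Lambda$. Then for every $A\in\Mat$,
$$
\|\{F,A\}_N\|_2\lesssim\Lambda\|F\|_\infty\|\nabla A\|_2 .
$$
\end{theorem}

Frequencies above $\sqrt N$ are out of reach of Proposition \ref{Star}. For them we need a lemma, which says that a matrix of frequency $\ell\ge\sqrt N$ connects coherent states at a distance of about $\ell/N$.

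\begin{lemma}\label{Off}
For $f\in C(\Sp)$, $A\in\Mat$ and $y\in\Sp$,
\begin{gather}
\|[Tf,A]\|_2^2\le N\iint|f(x)-f(y')|^2\,|\langle e_x,Ae_{y'}\rangle|^2\,dx\,dy',\label{Off1}\\
N\int|x-y|^2|\langle e_x,Ae_y\rangle|^2\,dx\lesssim\frac1N|Ae_y|^2+\frac1{N^2}\sum_a|(\nabla_aA)e_y|^2 .\label{Off2}
\end{gather}
\end{lemma}
\begin{proof}
Since $T1=I$, for every $B\in\Mat$ we have $\|B\|_2^2=N\iint|\langle e_x,Be_{y'}\rangle|^2$ and
$$
\langle B,[Tf,A]\rangle=N\iint\overline{\langle e_x,Be_{y'}\rangle}\,\big(f(x)-f(y')\big)\langle e_x,Ae_{y'}\rangle\,dx\,dy' .
$$
The Cauchy-Schwarz inequality gives (\ref{Off1}).

For (\ref{Off2}) we may take $y$ to be the north pole. Put $u=Ae_y$ and $\mathsf n=s-J_3$. The left side equals
$$
\langle u,T(2-2x_3)u\rangle=\frac2{s+1}\langle u,(1+\mathsf n)u\rangle .
$$
The Casimir identity reads $N\mathsf n=J_-J_++\mathsf n^2$, so $N\langle u,\mathsf nu\rangle=|J_+u|^2+|\mathsf nu|^2$. Both $J_+$ and $\mathsf n$ annihilate $e_y$. Hence $J_+u=[J_+,A]e_y$ and $\mathsf nu=-[J_3,A]e_y$, which proves the claim.
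\end{proof}

\begin{proof}[Proof of Theorem \ref{Bracket}]
Write $A=A'+A''$, where $A'=\sum_{\ell\le\sqrt N}A_\ell$. Then $\sqrt N\|A''\|_2\le\|\nabla A\|_2$.

Suppose first that $\Lambda\le\sqrt N/8$, so that $N\ge64$. By Lemma \ref{Upper} we have $F=Tf$, where $f$ has Lipschitz constant $\lesssim\Lambda\|F\|_\infty$. Apply (\ref{Off1}), and integrate (\ref{Off2}) in $y$ using $\int|Be_y|^2dy=\|B\|_2^2$. This gives
$$
\|\{F,A''\}_N\|_2\lesssim\Lambda\|F\|_\infty\big(\sqrt N\|A''\|_2+\|\nabla A''\|_2\big)\lesssim\Lambda\|F\|_\infty\|\nabla A\|_2 .
$$
By Lemma \ref{Loc}, the matrix $\{F,A'\}_N$ has frequency at most $2\sqrt N$. By (\ref{Beta}), its norm is therefore comparable to the $L^2$ norm of its symbol. Proposition \ref{Star} and (\ref{BernZ}) bound the latter by
$$
2\sum_{k\ge1}\frac{N(2/N)^k}{k!}\,(2\Lambda)^k\|F\|_\infty\,(2\sqrt N)^{k-1}\|\nabla A\|_2\lesssim\Lambda\|F\|_\infty\|\nabla A\|_2 .
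$$

Suppose now that $\Lambda>\sqrt N/8$. The trivial bound gives
$$
\|\{F,A''\}_N\|_2\le N\|F\|_\infty\|A''\|_2\le8\Lambda\|F\|_\infty\|\nabla A\|_2 .
$$
For $A'$ we exchange the roles of the two factors. By (\ref{Beta}) we can write $A'=Ta$ with $\|\nabla a\|_2\lesssim\|\nabla A\|_2$. The pointwise characterization of Sobolev functions \cite{Haj} provides a multiple $h$ of the maximal function of $|\nabla a|$ such that
$$
|a(x)-a(y)|\le|x-y|\big(h(x)+h(y)\big),\qquad\|h\|_2\lesssim\|\nabla a\|_2 .
$$
Insert this in (\ref{Off1}) for $[Ta,F]$. In the term with $h(y)^2$, integrate first in $x$ and apply (\ref{Off2}) to $F$. In the term with $h(x)^2$, integrate first in $y$ and apply (\ref{Off2}) to $F^*$. Together with (\ref{Bern}), this yields
$$
\|[A',F]\|_2\lesssim\Big(\frac1{\sqrt N}+\frac\Lambda N\Big)\|F\|_\infty\|\nabla A\|_2 .
$$
Multiplying by $\hbar^{-1}\le N$ and using $\sqrt N<8\Lambda$ completes the proof.
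\end{proof}

\subsection{Commutators with Fourier Multipliers}
For $0<\alpha\le2$ and $1\le R\le\infty$ define
$$
w(\ell)=\ell^{-\alpha}\big(1+\ell^2/R^2\big)^{-2},\qquad\|A\|_w^2=\sum_{\ell\ge1}w(\ell)\|A_\ell\|_2^2 .
$$
Let $\Gr A=\sum_{\ell\ge1}m(\ell)A_\ell$ be a real multiplier such that
\begin{equation}\label{Symb}
|m(\ell)|+\ell\,|m(\ell+1)-m(\ell)|\le C_0w(\ell),\qquad\ell\ge1 .
\end{equation}

\begin{theorem}\label{Comm}
Let $\Lambda\le R$ be a positive integer. If $F$ and $A$ are Hermitian and $F$ has frequency at most $\Lambda$, then
$$
\big|\langle\{F,A\}_N,\Gr A\rangle\big|\lesssim C_0\Lambda^2\|F\|_\infty\|A\|_w^2 .
$$
\end{theorem}
\begin{proof}
The operator $D=\{F,\cdot\}_N$ is skew-adjoint on Hermitian matrices and annihilates scalars. For $p\ge0$, let $A^{(p)}$ be the part of $A$ with $p\Lambda<\ell\le(p+1)\Lambda$. By Lemma \ref{Loc}, $D$ couples only equal or adjacent blocks. Thus $\langle DA,\Gr A\rangle=\sum_{p\ge0}\Sigma_p$, where
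$$
\Sigma_p=\langle DA^{(p)},\Gr A^{(p)}\rangle+\langle DA^{(p)},\Gr A^{(p+1)}\rangle+\langle DA^{(p+1)},\Gr A^{(p)}\rangle .
$$

Let $p\ge1$. By skew-adjointness, $\Sigma_p$ does not change when a constant is subtracted from $m$. On the interval $(p\Lambda,(p+2)\Lambda]$, the weight is comparable to $w(p\Lambda)$ and the oscillation of $m$ is $\lesssim C_0w(p\Lambda)/p$. By Theorem \ref{Bracket}, the norm of $D$ on these two blocks is $\lesssim p\Lambda^2\|F\|_\infty$. Therefore
$$
|\Sigma_p|\lesssim C_0\Lambda^2\|F\|_\infty\big(\|A^{(p)}\|_w^2+\|A^{(p+1)}\|_w^2\big).
$$

For $p=0$, move $D$ onto the factor containing $\Gr$, and put $B=A^{(0)}+A^{(1)}$. Theorem \ref{Bracket} gives $|\Sigma_0|\lesssim\Lambda\|F\|_\infty\|B\|_2\|\nabla\Gr B\|_2$. Since $w(\ell)\simeq\ell^{-\alpha}$ for $\ell\le2\Lambda$, we have
$$
\|B\|_2\lesssim\Lambda^{\alpha/2}\|A\|_w,\qquad\|\nabla\Gr B\|_2\lesssim C_0\Lambda^{1-\alpha/2}\|A\|_w .
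$$
Summing over $p$ proves the theorem.
\end{proof}

\section{Hydrodynamic Limits}\label{S4}
We consider the interactions
$$
v(x,y)=|x-y|^{\alpha-2}\quad(0<\alpha<2),\qquad v(x,y)=-2\log|x-y|\quad(\alpha=2).
$$
By the Funk-Hecke formula, the integral operator with kernel $v$ acts on spin $\ell\ge1$ as multiplication by
$$
\hat v(\ell)=c_\alpha\frac{\Gamma(\ell+1-\alpha/2)}{\Gamma(\ell+1+\alpha/2)},\qquad c_\alpha>0,\quad c_2=1 .
$$
In particular $\hat v(\ell)\simeq\ell^{-\alpha}$ and $|\hat v(\ell+1)-\hat v(\ell)|\lesssim\ell^{-\alpha-1}$. We write $\|f\|_v^2=\sum_{\ell\ge1}\hat v(\ell)\|f_\ell\|_2^2$. For $\alpha=2$ this is $\|f\|_{-1}^2$.

When $\alpha=2$, equation (\ref{Fluid}) is the Euler equation for the vorticity $\omega-\int\omega$. For real $\omega_0\in L^\infty$ it has a unique bounded weak solution. This solution is continuous in time with values in $L^2$ and conserves all $L^p$ norms; see \cite{Yud}, and \cite{Tay} for the equation on surfaces. We call it the \emph{Yudovich solution}.

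\subsection{Yudovich Theory for Zeitlin's Model}
Zeitlin's model is the equation
\begin{equation}\label{Zeit}
\dot W=\{\Gr W,W\}_N,\qquad m(\ell)=\frac1{\ell(\ell+1)},
\end{equation}
for a Hermitian matrix $W$. It conserves the spectrum of $W$ and the energy $\langle W,\Gr W\rangle$. Condition (\ref{Symb}) holds with $\alpha=2$ and $R=\infty$.

\begin{theorem}\label{Stab}
There is an absolute constant $C$ with the following property. Let $W,W'$ solve (\ref{Zeit}), with $\|W(0)\|_\infty\le1$ and $\|W'(0)\|_\infty\le1$. Then $y(t)=\|W(t)-W'(t)\|_{-1}$ satisfies
$$
y(t)\le\min\big\{4\,y(0)^{\exp(-Ct)},\;N^{Ct}y(0)\big\},\qquad t\ge0 .
$$
\end{theorem}
\begin{proof}
Put $A=W-W'$ and $F_j=\vartheta_j\Gr W'$. Then $\|A\|_2\le2$, $y<2$, and $\|F_j\|_\infty\lesssim4^{-j}$ by (\ref{LP}). By antisymmetry,
$$
\frac12\frac{d}{dt}y^2=\sum_{j\ge1}\langle\{F_j,A\}_N,\Gr A\rangle .
$$
Theorem \ref{Comm} bounds each term by $Cy^2$. Only $O(\log N)$ terms are nonzero, which gives the second bound. Theorem \ref{Bracket} also bounds the $j$-th term by $\|A\|_2\|\{F_j,\Gr A\}_N\|_2\lesssim2^{-j}y$. Using this when $2^j>4/y$, we find $\frac d{dt}y^2\lesssim y^2\log(4/y)$. Integration gives the first bound.
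\end{proof}

In particular, the Lyapunov exponents of (\ref{Zeit}) are $O(\log N)$ on the unit ball of the operator norm. The next theorem compares with the Euler equation, and needs no bound on the spectrum of $W$.

\begin{theorem}\label{Conv}
Let $\omega$ be a Yudovich solution, and let $W$ solve (\ref{Zeit}) with $\|\U W(0)-\omega_0\|_{-1}\le1$. Then for all $t\ge0$,
$$
\|\U W(t)-\omega(t)\|_{-1}\le C\big(\|\U W(0)-\omega_0\|_{-1}+N^{-1/2}\big)^{\exp(-Ct)},
$$
where $C$ depends only on an upper bound for $\|\omega_0\|_\infty$.
\end{theorem}

The proof is given in Subsection \ref{Rel}, together with that of the quantum result.

\begin{corollary}
Let $W(0)=T\omega_0$, or let $W(0)=\U^*\omega_0$ be the truncation of $\omega_0$. Then $\|\U W(t)-\omega(t)\|_{-1}\le CN^{-\frac12\exp(-Ct)}$, and $\U W\to\omega$ in $L^2$ locally uniformly in time.
\end{corollary}
\begin{proof}
By (\ref{Beta}), the initial error is $O(N^{-1/2})$ in both cases. The means agree, and $\|\U W(t)\|_2\le\|\omega_0\|_2=\|\omega(t)\|_2$. Hence $\|\U W-\omega\|_2^2\le2\int\omega\,(\omega-\U W)$. This tends to zero uniformly on bounded time intervals, because on such intervals $\omega(t)$ stays in a compact subset of $L^2$.
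\end{proof}

\begin{remark}
Other normalizations, such as $\hbar=2/\sqrt{N^2-1}$, rescale time by a factor $1+O(1/N)$. Since $\|\partial_t\omega\|_{-1}$ is bounded, the statements are unaffected.
\end{remark}

\subsection{Fermions in the Lowest Landau Level}
The map $u\mapsto\sqrt N\langle e_x,u\rangle$ identifies $V$ with the lowest Landau level of a monopole of flux $N-1$. Under this map, $Tf$ is the compression of multiplication by $f$. For $1\le M\le N$, Haldane's Hamiltonian generates the following evolution of a unit vector $\Psi\in\bigwedge^MV$:
\begin{equation}\label{Schr}
i\hbar\,\partial_t\Psi=H\Psi,\qquad H=\frac1M\sum_{i<j}\mathbf v^{(ij)},\qquad
\mathbf v=N^2\iint v(x,y)\,P_x\otimes P_y\,dx\,dy .
\end{equation}
Superscripts indicate the particles on which an operator acts. The factors $\hbar$ and $1/M$ only fix the unit of time.

Let $Y_{\ell\mu}$ be a real orthonormal basis of spherical harmonics, and put $\rho(B)=M^{-1}\sum_iB^{(i)}$ for $B\in\Mat$. We compare a state with a real function $\omega$ by means of
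\begin{equation}\label{DefD}
\D(\Psi,\omega)^2=\sum_{\ell\ge1}\hat v(\ell)\sum_\mu\Big|\Big(\rho(TY_{\ell\mu})-\int Y_{\ell\mu}\,\omega\Big)\Psi\Big|^2 .
\end{equation}
Along solutions we write $\D(t)=\D(\Psi(t),\omega(t))$. The following is the main theorem of the paper.

\begin{theorem}\label{Hall}
Let $\Psi$ solve (\ref{Schr}).

(1) Let $\alpha=2$, let $\omega$ be a Yudovich solution, and suppose $\D(0)\le1$. Then for all $t\ge0$,
$$
\D(t)\le C\big(\D(0)+M^{-1/2}\big)^{\exp(-Ct)},
$$
where $C$ depends only on an upper bound for $\|\omega_0\|_\infty$.

(2) Let $0<\alpha<2$, and let $\omega$ solve (\ref{Fluid}) on $[0,t_*]$, with $\omega$ and $\psi$ bounded in $C^3$. Then for $0\le t\le t_*$,
$$
\D(t)^2\le Ce^{Ct}\Big(\D(0)^2+\frac{N^{1-\alpha/2}}M\Big),
$$
where $C$ depends only on $\alpha$ and the $C^3$ bound.
\end{theorem}

\begin{remark}
Smallness of $\D$ is a law of large numbers for the positions $x_1,\dots,x_M$ of the particles, distributed according to $|\Psi|^2$. Indeed, suppose $\int\omega=1$ and let $f$ be real. The Cauchy-Schwarz inequality and $T(f^2)-(Tf)^2\le\|f\|_\infty^2$ give
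$$
\E\Big|\frac1M\sum_if(x_i)-\int f\omega\Big|^2\le\D(\Psi,\omega)^2\sum_{\ell\ge1}\frac{\|f_\ell\|_2^2}{\hat v(\ell)}+\frac{\|f\|_\infty^2}M .
$$
\end{remark}

The one-particle density of a state in $\bigwedge^MV$ is at most $N/M$. We check that this is the only restriction on the initial data. Let $E_{\ell\mu}=\U^*Y_{\ell\mu}$ for $\ell<N$. These matrices form a Hermitian orthonormal basis of $\Mat$, and
\begin{equation}\label{Basis}
TY_{\ell\mu}=\beta_\ell^{1/2}E_{\ell\mu},\qquad\sum_\mu E_{\ell\mu}^2=(2\ell+1)I,
\end{equation}
where the second identity follows from Schur's lemma. The construction below is in the spirit of Lieb's variational principle \cite{Lieb}.

\begin{proposition}\label{Slater}
Let $0\le\omega_0\le N/M$ and $\int\omega_0=1$. There is a Slater determinant $\Psi$ such that $\D(\Psi,\omega_0)^2$ is at most $C(\log N)/M$ if $\alpha=2$, and at most $CN^{1-\alpha/2}/M$ if $\alpha<2$. The constant depends only on $\alpha$ and an upper bound for $\|\omega_0\|_2$.
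\end{proposition}
\begin{proof}
The matrix $Q=\frac MNT\omega_0$ has eigenvalues $q_k\in[0,1]$ with sum $M$. By \cite{Sri}, there is a random set $I$ of exactly $M$ indices such that $\mathbb P(k\in I)=q_k$ and the events $k\in I$ have nonpositive pairwise covariances. Their covariance matrix has zero row sums, so it is at most $2\,\mathrm{diag}(q_k)$.

Let $\Psi_I$ be the Slater determinant of the corresponding eigenvectors, and let $B$ be Hermitian. In the state $\Psi_I$, the observable $M\rho(B)$ has mean $\sum_{k\in I}B_{kk}$ and variance at most $\sum_{k\in I}(B^2)_{kk}$. Consequently,
$$
\E\,\big|\big(\rho(B)-\langle T\omega_0,B\rangle\big)\Psi_I\big|^2\le\frac3{M^2}\Tr(QB^2).
$$
Taking $B=TY_{\ell\mu}$ and using (\ref{Basis}), we obtain
$$
\E\,\D(\Psi_I,\omega_0)^2\le\frac6M\sum_{\ell\ge1}(2\ell+1)\beta_\ell\hat v(\ell)+2\|\Be\omega_0-\omega_0\|_v^2 .
$$
By (\ref{Beta}), the sum is $O(\log N)$ or $O(N^{1-\alpha/2})$ respectively, and the last term is $O(N^{-\alpha/2})$. Some choice of $I$ does at least as well as the average.
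\end{proof}

At a fixed filling fraction, we thus obtain the rate $(N^{-1}\log N)^{\frac12\exp(-Ct)}$ for the Euler equation and the rate $N^{-1/4}$ for the SQG equation.

\subsection{The Relative Energy Estimate}\label{Rel}
We prove Theorems \ref{Conv} and \ref{Hall} together. The multiplier of $\Gr$ is
$$
\text{(Z)}\quad m(\ell)=\hat v(\ell),\ \alpha=2,\ R=\infty;\qquad\qquad
\text{(L)}\quad m(\ell)=\beta_\ell\hat v(\ell),\ R=\sqrt N,
$$
for Zeitlin's model and for the Landau level respectively. In both cases (\ref{Symb}) holds with $C_0\lesssim1$; in case (L) this follows from (\ref{Beta}). Two lemmas are needed. The first says that the first two moments of the quantum density behave like those of a random solution of a matrix equation.

\begin{lemma}\label{Moment}
In case (L), there is for each $t$ a Gaussian random Hermitian matrix $W(t)$ such that $\D(t)^2=\E\|\sigma W(t)-\omega(t)\|_v^2$ and
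\begin{equation}\label{Mom}
\frac d{dt}\E W=\E\{\Gr W,W\}_N,\qquad\E\langle W,\Gr W\rangle\ \text{is constant}.
\end{equation}
Furthermore, for every $\Lambda\ge\sqrt N$,
\begin{equation}\label{Pauli}
\E\sum_{\ell\le\Lambda}\|W_\ell\|_2^2\lesssim\frac{\Lambda^2}M .
\end{equation}
\end{lemma}
\begin{proof}
For Hermitian $B,B'$ we prescribe
$$
\E\langle W,B\rangle=\langle\Psi,\rho(B)\Psi\rangle,\qquad
\E\langle W,B\rangle\langle W,B'\rangle=\mathrm{Re}\,\langle\rho(B)\Psi,\rho(B')\Psi\rangle .
$$
The resulting covariance is positive semidefinite, so such a Gaussian matrix exists. The formula for $\D$ follows from $\sigma=T^*$.

Expand $v$ in spherical harmonics and use (\ref{Basis}). Up to an additive scalar,
$$
H=\frac M2\sum_{\ell\ge1}\sum_\mu m(\ell)\,\rho(E_{\ell\mu})^2 .
$$
Conservation of $\langle\Psi,H\Psi\rangle$ is then the second statement in (\ref{Mom}). Since $[\rho(B),\rho(B')]=\frac{i\hbar}M\rho(\{B,B'\}_N)$, we also have
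$$
\frac d{dt}\langle\Psi,\rho(B)\Psi\rangle
=\sum_{\ell\ge1}\sum_\mu m(\ell)\,\mathrm{Re}\,\big\langle\rho(\{B,E_{\ell\mu}\}_N)\Psi,\rho(E_{\ell\mu})\Psi\big\rangle
=\E\big\langle W,\{B,\Gr W\}_N\big\rangle .
$$
By antisymmetry this is the first statement.

For (\ref{Pauli}), let $r=\Lambda^{-2}$ and write $e^{r\Delta}=\int p_r(g)\tau_g\,dg$, where the heat kernel $p_r$ is a probability density. If $\mathsf X$ is the exchange operator on $V\otimes V$, then $\sum_{\ell,\mu}E_{\ell\mu}\otimes E_{\ell\mu}=N\mathsf X$. Applying $e^{r\Delta}$ to the first factor gives
$$
\sum_{\ell,\mu}e^{-r\ell(\ell+1)}E_{\ell\mu}\otimes E_{\ell\mu}=N\int p_r(g)\,\big(\pi(g)\otimes\pi(g)^*\big)\mathsf X\,dg .
$$
Each exchange acts on $\Psi$ as $-1$. For a unitary $U$ we have
$$
\sum_{i\ne j}U^{(i)}(U^*)^{(j)}=M^2\rho(U)\rho(U)^*-M\ge-M .
$$
The terms with $i\ne j$ therefore contribute at most $N/M$ to $\E\langle W,e^{r\Delta}W\rangle$. By (\ref{Basis}), the terms with $i=j$ contribute $M^{-1}\sum_\ell(2\ell+1)e^{-r\ell(\ell+1)}\lesssim\Lambda^2/M$. This proves (\ref{Pauli}).
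\end{proof}

The second lemma constructs an approximate matrix solution. Let $1\le K\le\sqrt N/8$, and put $\omega_K=S_K\omega$ and $\psi_K=S_K\psi$, where $\psi$ is normalized to have mean zero. Let $\widetilde W$ be the Hermitian matrix with $\sigma\widetilde W=\omega_K$, and define
$$
\widetilde P=\Gr\widetilde W,\qquad\mathcal R=\partial_t\widetilde W-\{\widetilde P,\widetilde W\}_N,\qquad L=\sum_{j\ge1}4^j\|\vartheta_j\widetilde P\|_\infty .
$$
From now on, implicit constants may depend on the quantities allowed in the theorems.

\begin{lemma}\label{Cons}
If $\alpha=2$ and $\omega$ is a Yudovich solution, then $L\lesssim\log(2K)$ and $\|\sigma\mathcal R\|_{-1}\lesssim K^{-1}$. Under the assumptions of Theorem \ref{Hall}(2), $L\lesssim1$ and $\|\sigma\mathcal R\|_2\lesssim K^{-2}$.
\end{lemma}
\begin{proof}
The symbol $p=\sigma\widetilde P$ equals $\psi_K$ in case (Z) and $\Be\psi_K$ in case (L). By Lemma \ref{Upper}, $\|\vartheta_j\widetilde P\|_\infty\lesssim\|\vartheta_j\psi\|_\infty$, and this block vanishes for $2^j\ge4K$. The bounds on $L$ now follow from (\ref{LP}).

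By Proposition \ref{Star}, $\sigma\mathcal R=r_1+r_2-r_3$, where
$$
r_1=S_K\{\psi,\omega\}-\{\psi_K,\omega_K\},\qquad r_2=\{\psi_K-p,\omega_K\},\qquad r_3=\sum_{k\ge2}\gamma_k\Gamma_k(p,\omega_K).
$$
Let $\kappa$ be the kernel of $S_K$ in (\ref{Ker}). The bracket is rotation invariant, so the identity of Constantin, E and Titi \cite{CET} takes the form
$$
r_1=\frac12\iint\kappa(g)\kappa(g')\,\{\tau_g\psi-\tau_{g'}\psi,\ \tau_g\omega-\tau_{g'}\omega\}\,dg\,dg' .
$$

Suppose $\alpha=2$. Integration by parts gives $\|\{f,h\}\|_{-1}\le\|\nabla f\|_2\|h\|_\infty$. We also have $\|\nabla(\tau_g\psi-\psi)\|_2\lesssim|g|\,\|\Delta\psi\|_2$. Hence $\|r_1\|_{-1}\lesssim K^{-1}$ by (\ref{Ker}), and $\|r_2\|_{-1}\lesssim K/N$ by (\ref{Beta}).

To estimate $r_3$, we pair it with a function $h$ satisfying $\|\nabla h\|_2\le1$. By Lemma \ref{Loc} we may assume that $h$ has frequency at most $2K$. Integrating by parts on $\Gp$,
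$$
\int h\,\Gamma_k(p,\omega_K)=(-1)^k\int\omega_K\Big[Z_+^k\big(hZ_-^kp\big)-Z_-^k\big(hZ_+^kp\big)\Big].
$$
Expand by Leibniz's rule. The two terms in which $h$ is not differentiated cancel, by (\ref{Sym}). Each remaining term has at least one derivative on $h$ and at least two on $p$. By (\ref{BernZ}), the integral is therefore at most $2^{k+1}(4K)^{2k-3}\|\omega_K\|_\infty\|\Delta p\|_2$ in absolute value. It follows that
$$
\|r_3\|_{-1}\lesssim\frac N{K^3}\sum_{k\ge2}\frac{(64K^2/N)^k}{k!}\lesssim\frac KN .
$$
Since $K/N\le K^{-1}$, the first case is proved.

In the smooth case, the integrand of $r_1$ contains a bracket of size $O((|g|+|g'|)^2)$, so $\|r_1\|_2\lesssim K^{-2}$. By (\ref{Beta}), $\|r_2\|_2\lesssim N^{-1}\|\psi\|_{H^3}$. Finally, (\ref{BernZ}) gives $\|\Gamma_k(p,\omega_K)\|_2\lesssim(2K)^{2k-4}$ for $k\ge2$, so $\|r_3\|_2\lesssim N^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Conv} and \ref{Hall}]
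In case (L), let $W$ be given by Lemma \ref{Moment}. In case (Z), let $W$ be the solution of (\ref{Zeit}), which satisfies (\ref{Mom}) trivially. Put
$$
A=W-\widetilde W,\qquad\En=\E\langle A,\Gr A\rangle .
$$
Up to a constant, $\En$ equals $-2\langle\E W,\widetilde P\rangle+\langle\widetilde W,\widetilde P\rangle$. Thus (\ref{Mom}) gives, for almost every $t$,
$$
\tfrac12\dot\En=-\E\langle\{\Gr W,W\}_N,\widetilde P\rangle-\E\langle\partial_t\widetilde W,\Gr A\rangle .
$$
By antisymmetry, the first term equals $\E\langle\{\widetilde P,W\}_N,\Gr A\rangle$. Hence
$$
\tfrac12\dot\En=\E\langle\{\widetilde P,A\}_N,\Gr A\rangle-\E\langle\mathcal R,\Gr A\rangle .
$$
Theorem \ref{Comm} applies to each nonzero block $\vartheta_j\widetilde P$, since $2^j<4K\le\sqrt N$. The first term is therefore $O(L\,\E\|A\|_w^2)$. The matrix $\mathcal R$ has frequency at most $2K$, so by (\ref{Beta}) the second term is $O(\|\sigma\mathcal R\|_v\,\En^{1/2})$.

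In case (Z), $\E\|A\|_w^2\lesssim\En$. In case (L), $w(\ell)\lesssim m(\ell)$ for $\ell\le\sqrt N$, while $A_\ell=W_\ell$ for $\ell>\sqrt N$. Applying (\ref{Pauli}) on dyadic intervals, we get
$$
\E\sum_{\ell>\sqrt N}w(\ell)\|W_\ell\|_2^2\lesssim\sum_{\Lambda=2^k\sqrt N,\ k\ge0}\frac{N^2}{\Lambda^{\alpha+4}}\cdot\frac{\Lambda^2}M\lesssim\frac{N^{1-\alpha/2}}M .
$$
With $\varepsilon=0$ in case (Z) and $\varepsilon=N^{1-\alpha/2}/M$ in case (L), we conclude that
\begin{equation}\label{Gron}
\dot\En\lesssim L(\En+\varepsilon)+\|\sigma\mathcal R\|_v\,\En^{1/2}.
\end{equation}

Let $\delta(t)$ be the quantity to be estimated: $\|\U W-\omega\|_{-1}$ in case (Z), and $\D$ in case (L). In these two cases $\En$ equals $\|\U W-\U\widetilde W\|_{-1}^2$ and $\E\|\sigma W-\omega_K\|_v^2$ respectively. By (\ref{Beta}),
\begin{equation}\label{Close}
|\delta-\En^{1/2}|\lesssim K^{-1}.
\end{equation}
Conservation of energy also gives the rough bound $\delta(t)\le\delta(0)+C$.

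For Theorem \ref{Hall}(2), note that $\varepsilon\ge1/N$. If $N<64$, the rough bound suffices. Otherwise take $K=\sqrt N/8$. By Lemma \ref{Cons} and (\ref{Gron}), $\dot\En\lesssim\En+\varepsilon$. The result follows from Gr\"onwall's lemma and (\ref{Close}).

Now let $\alpha=2$. Put $d=\delta+N^{-1/2}$ in case (Z) and $d=\delta+M^{-1/2}$ in case (L). We claim that there are constants $C_1,C_2\ge1$ such that
\begin{equation}\label{Step}
d(t+h)\le C_2\,d(t)^{1-C_1h},\qquad t\ge0,\quad0\le h\le h_0:=\frac1{2C_1}.
\end{equation}
If $d(t)>1/8$, this follows from the rough bound. Otherwise take $K=1/(8d(t))$, and keep this value on $[t,t+h]$. Then $1\le K\le\sqrt N/8$ and $\varepsilon\le K^{-2}$. By Lemma \ref{Cons} and (\ref{Gron}), the function $z=\En+K^{-2}$ satisfies $\dot z\le2C_1\log(2K)\,z$ for a suitable $C_1$. Using (\ref{Close}) at both ends of the interval,
$$
d(t+h)\lesssim z(t+h)^{1/2}\le(2K)^{C_1h}z(t)^{1/2}\lesssim d(t)^{1-C_1h}.
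$$
This proves the claim.

Iterating (\ref{Step}) gives $d(kh_0)\le C_2^2\,d(0)^{2^{-k}}$ for all integers $k\ge0$. Write $t=kh_0+h$ with $0\le h<h_0$. One more application gives $d(t)\lesssim d(0)^\theta$, where
$$
\theta=2^{-k}(1-C_1h)\ge4^{-C_1t}.
$$
Here we used $1-x\ge4^{-x}$ for $0\le x\le\frac12$. Since $d(0)\le2$, this proves Theorem \ref{Conv} and Theorem \ref{Hall}(1).
\end{proof}

\begin{remark}
The decay of the exponent in time is the same as in Yudovich's stability estimate for the Euler equation. We do not know whether it is attained by the matrix or the quantum dynamics. For $\alpha<2$ the theorem says nothing about rough solutions, or about times after a possible loss of regularity.
\end{remark}

\end{document}
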